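\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }{\thmnumber{(#2)}\thmname{ #1}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }{\thmnumber{(#2)}\thmname{ #1}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{mydef}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{rmk}[equation]{Remark.}
\newtheorem{exa}[equation]{Examples.}
\newcommand\R{\mathbb R}
\newcommand\af{\mathfrak a}
\newcommand\cf{\mathfrak c}
\newcommand\nf{\mathfrak n}
\newcommand\pf{\mathfrak p}
\newcommand\sfr{\mathfrak s}
\newcommand\AC{\mathcal A}
\newcommand\CC{\mathcal C}
\newcommand\FC{\mathcal F}
\newcommand\MC{\mathcal M}
\newcommand\NC{\mathcal N}
\newcommand\PC{\mathcal P}
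\newcommand\Ex{\mathsf E}
\newcommand\Prob{\mathsf{Pr}}
\newcommand\Rs{\mathsf R}
\newcommand\Ws{\mathsf W}
\newcommand\pp{\mathsf p}
\newcommand\dist{\mathsf d}
\newcommand\md{\boldsymbol\delta}
\newcommand\ep{\varepsilon}
\newcommand\Sol{\mathsf{Sol}}

\begin{document}

\title[Brownian motion on solvable geometries]
{Brownian motion on solvable geometries:\\ the minimal harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a triangular (split solvable) Lie group $S$ act properly and with compact quotient on a manifold, preserving a second order elliptic operator. Examples are $\Sol$, the horocyclic products of any number of hyperbolic planes, and all manifolds with a proper cocompact action of a real linear algebraic group. We determine all minimal positive harmonic functions, without assumptions on rank, curvature, self-adjointness or spectral gap. They are in bijection with the pairs formed by a harmonic exponential and a subgroup $P$ that satisfies a finitely checkable linear condition. The diffusion conditioned by such a function has an asymptotic velocity and contracts $S/P$ to a point.

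The hard case is the critical one, where some roots vanish on the velocity. There we prove uniqueness of the stationary Radon measure on $S/P$ in every dimension, even when the associated affine recursion is transient.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Take $m$ hyperbolic planes, each with a Busemann function as its height, and keep the $m$-tuples of points whose heights add up to $0$. For $m=2$ this is $\Sol$. Replacing one or both planes by a tree gives treebolic space or a Diestel--Leader graph. {\sc Bendikov, Saloff-Coste, Salvatori and Woess}~\cite{BSSW1} described how Brownian motion on treebolic space escapes to infinity, as a step towards the positive harmonic functions, which they studied in \cite{BSSW2}. The same programme was carried out by {\sc Woess}~\cite{Wo} for the graphs and by {\sc Brofferio, Salvatori and Woess}~\cite{BSW} for $\Sol$. The answers resemble each other closely. The proofs use a one-dimensional height and an operator adapted to the two factors.

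Which general theorem lies behind these examples? We answer this for smooth spaces. Let $M$ be a connected manifold on which a simply connected triangular Lie group $S$ acts properly and cocompactly, and let $L$ be \emph{any} $S$-invariant elliptic operator of second order. Every real linear algebraic group has a closed cocompact triangular subgroup. So the setting includes all left invariant elliptic operators on such groups and all their homogeneous Riemannian manifolds with compact isotropy.

Several classical theories concern special cases. The minimal harmonic functions on abelian and nilpotent groups are exponentials, by {\sc Choquet and Deny}~\cite{CD} and {\sc Margulis}~\cite{Ma}; see {\sc Lin and Pinchover}~\cite{LP} for cocompact actions. Symmetric spaces and semisimple groups were treated by {\sc Karpelevich}~\cite{Ka} and {\sc Furstenberg}~\cite{Fu}, see also \cite{GJT}, and the affine group of the line by {\sc Molchanov}~\cite{Mo}. In negative curvature there are the results of {\sc Ancona}~\cite{An} for coercive operators and of {\sc Damek, Hulanicki and Urban}~\cite{DHU} for homogeneous manifolds at the bottom of the spectrum. For solvable groups of higher rank, the \emph{bounded} harmonic functions are known from {\sc Raugi}~\cite{Ra1} and {\sc Damek and Hulanicki}~\cite{DH}.

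The closest predecessor is {\sc Raugi}~\cite{Ra2}, on positive harmonic functions of random walks on a class of connected solvable groups. The general shape of our answer, an exponential times the density of a stationary Radon measure, goes back to \cite{Fu} and \cite{Ra2}. We quote the latter from memory and claim no priority for Theorem \ref{thm:escape} within the class treated there. To our knowledge, uniqueness of those measures in higher rank, and the decision which of them give minimal functions, have remained open. Uniqueness for critical affine recursions is due to {\sc Babillot, Bougerol and \'Elie}~\cite{BBE} for scalar linear parts. It has been extended to positive matrices \cite{BPP} and, very recently, to strongly irreducible proximal ones \cite{ABP}. Our linear parts are triangular, and the recursion can be transient.

In \S\ref{sec:geometry} we study the homogeneous spaces $S/P$. For a vector $v$ in the ``height space'' $\af=S/[S,S]$ we define the \emph{$v$-saturated} subgroups $P$ by means of a convex cone of paths in $\af$. In \S\ref{sec:Laplacians} we recall the set $\Xi\subset\af^*$ of exponents of harmonic exponentials and the drift $v(\theta)$ attached to $\theta\in\Xi$. We then state the main result, Theorem \ref{thm:main}: there is a bijection
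$$
\bigl\{(\theta,P):\theta\in\Xi,\ P\text{ is $v(\theta)$-saturated}\bigr\}
\longrightarrow\{\text{normalised minimal harmonic functions}\}.
$$
The function attached to $(\theta,P)$ is the only normalised positive harmonic function that transforms under $P$ by a certain explicit character. For each $\theta$ there are finitely many $S$-orbits.

In \S\ref{sec:rw} we estimate the random matrix products induced by the diffusion. In \S\ref{sec:boundary} we show that the diffusion conditioned by a minimal function has a velocity and contracts $S/P$, where $P$ is the stabiliser of that function. In \S\ref{sec:Radon} we treat the stationary Radon measures, and \S\ref{sec:minimal} contains the proof of the main theorem and examples.

Three borrowed ideas should be named. The flow argument in \S\ref{sec:boundary} adapts the principle behind Margulis' non-divergence lemma, as in \cite{KM}. In \S\ref{sec:Radon} we use that a path which survives for a long time moves away from the killing boundary, as in {\sc Denisov and Wachtel}~\cite{DW}. The path functional of \S\ref{sec:geometry} is of last passage type; related ones occur for semisimple groups in \cite{BBO}.

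We do not determine the non-minimal points of the Martin boundary. Spaces with tree factors, treebolic space among them, are not covered, because \S\ref{sec:boundary} needs one-parameter subgroups.

\section{Geometry of triangular groups}\label{sec:geometry}

Throughout, $S$ is a simply connected Lie group whose Lie algebra has a flag of ideals $\sfr=\sfr_1\supset\dots\supset\sfr_{\dim S+1}=0$ with one-dimensional quotients. Then $\exp$ is a diffeomorphism, and the closed connected subgroups are the images of the subalgebras. The group $N=[S,S]$ is nilpotent, and we let the flag pass through its Lie algebra $\nf$. Write $a:S\to\af=S/N$ for the projection, and $\lambda(g)=\lambda(a(g))$ for $\lambda\in\af^*$. The map $\operatorname{Ad}g$ acts on $\sfr_i/\sfr_{i+1}$ by a factor $e^{\lambda_i(g)}$. The $\lambda_i\in\af^*$ are the \emph{roots}.

Let $P=\exp\pf$ be a closed connected subgroup and $Y=S/P$. Call $i$ a \emph{jump} if $\sfr_i\not\subset\pf+\sfr_{i+1}$. Choose $E_i\in\sfr_i\setminus\sfr_{i+1}$, with $E_i\in\pf$ when $i$ is not a jump. If $i_1<\dots<i_d$ are the jumps, put
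$$
Z_j=E_{i_j},\qquad \alpha_j=\lambda_{i_j},\qquad \md_P=\alpha_1+\dots+\alpha_d .
$$

\begin{lem}\label{lem:coord}
\emph{(a)} The map $(y_1,\dots,y_d)\mapsto\exp(y_dZ_d)\cdots\exp(y_1Z_1)P$ is an analytic diffeomorphism $\R^d\to Y$. Each $g\in S$ multiplies Lebesgue measure $dy$ by $e^{\md_P(g)}$, and $g\exp(Z_j)g^{-1}$ adds $e^{\alpha_j(g)}$ to the coordinate $y_j$.

\emph{(b)} The space $\PC$ spanned by $1$ and all functions $y_j\circ g$, $g\in S$, has finite dimension.
\end{lem}

\begin{proof}
(a) Let $S_i=\exp\sfr_i$. The normal subgroup $S_i/S_{i+1}\cong\R$ of $S/S_{i+1}$ acts on $S/PS_{i+1}$ with quotient $S/PS_i$. It acts freely if $i$ is a jump, and trivially otherwise. By induction, $y_1,\dots,y_j$ are global coordinates on $S/PS_{i_j+1}$, in which $\exp(tZ_j)$ adds $t$ to $y_j$. Modulo $S_{i_j+1}$ we have $g\exp(tZ_j)=\exp(e^{\alpha_j(g)}tZ_j)\,g$. Hence $(gy)_j-e^{\alpha_j(g)}y_j$ depends only on $g$ and $y_1,\dots,y_{j-1}$, and the assertions follow.

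(b) Realise $\sfr$ by matrices (Ado's theorem). In the resulting representation of $S$, the group $N$ is unipotent. The coordinates of $gP$ are computed recursively. Start with $\sigma=p=e$. At step $i$ we have $\sigma^{-1}gp^{-1}\in S_i$; let $c_i$ be its $E_i$-component. If $i=i_j$, then $y_j=e^{\lambda_i(\sigma)}c_i$, and we replace $\sigma$ by $\exp(y_jZ_j)\sigma$. Otherwise we replace $p$ by $\exp(c_iE_i)p$.

For $i\le\dim\af$ we have $\lambda_i=0$, and $c_i$ is linear in $a(g)$. For larger $i$, the number $\lambda_i(\sigma)$ is linear in $a(g)$, the number $c_i$ is a polynomial in the entries of $\sigma^{-1}gp^{-1}$, and $\exp(tE_i)$ is polynomial in $t$. So $y_j$ lies in the algebra generated by the matrix entries of $g$ and the exponential polynomials in $a(g)$. The translates of any element of that algebra span a space of finite dimension.
\end{proof}

We write $0$ for the base point of $Y$. We call $P$ \emph{contractive} if some $w\in\af$ satisfies $\alpha_j(w)<0$ for all $j$. The case $P=S$ is allowed. For contractive $P$ no $\alpha_j$ vanishes, so that $PN=S$, and the $\alpha_j$ are the weights of $P$ on $\sfr/\pf$.

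\begin{lem}\label{lem:affine}
Let $P$ be contractive. Then $Y$ is a closed, spanning subset of a finite-dimensional vector space $V$, with base point $0$, and the action of $S$ extends to an affine action on $V$. Its linear part $\Rs(g)$ is triangular in a suitable basis, with diagonal entries $e^{\beta(g)}$. The \emph{weights} $\beta$ are non-empty sums of the $\alpha_j$, with repetitions allowed. As $P$ varies, $\dim V$ is bounded and only finitely many weights occur.
\end{lem}

\begin{proof}
Embed $Y$ by evaluation into $V=\{\ell\in\PC^*:\ell(1)=1\}$, and take the image of $0$ as the origin. The image spans $V$, and it is closed because it is a graph over the coordinates $y_j$. Filter $\{f\in\PC:f(0)=0\}$ by the order of vanishing at $0$. The graded pieces embed into positive symmetric powers of $(\sfr/\pf)^*$. This gives the weights of $P$, and those of $S=PN$, since $N$ acts unipotently.

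The recursion above shows that $y_j$, pulled back to $N$, is a polynomial of degree bounded in terms of $S$. The same holds for $y_j\circ g$, because $g=np$ acts by $n'\mapsto n\,pn'p^{-1}$. Thus $\PC$ embeds into a fixed space of polynomials on $\nf$, on which $P$ acts through $\operatorname{Ad}$. This proves the last statement.
\end{proof}

We fix a norm on $V$ and write $\|g\|=\|\Rs(g)\|$. Let $\AC$ be the algebra spanned by $\Rs(S)$, and $\NC$ its ideal of strictly triangular elements. Choose $g_0\in S$ at which distinct weights take distinct values, and let $\pi_\beta\in\AC$ be the spectral projections of $\Rs(g_0)$. Then
\begin{equation}\label{eq:diag}
\Rs(g)-\sum_\beta e^{\beta(g)}\pi_\beta\in\NC\quad\text{for all }g\in S.
\end{equation}
A \emph{chain} is a sequence of weights $(\beta_1,\dots,\beta_q)$, $1\le q\le\dim V$, with $\pi_{\beta_1}\AC\,\pi_{\beta_2}\cdots\AC\,\pi_{\beta_q}\ne0$. Single weights are chains, and so are subsequences of chains.

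\begin{dfn}\label{dfn:sat}
Let $v\in\af$. The subgroup $P$ is \emph{$v$-admissible} if it is contractive and $\alpha_j(v)\le0$ for all $j$. A weight $\beta$ is then \emph{critical} if $\beta(v)=0$. For a continuous path $\gamma$ in $\af$, put
$$
T_P(\gamma;t,t')=\max\sum_{i=1}^q\beta_i\bigl(\gamma(t_i)-\gamma(t_{i-1})\bigr).
$$
The maximum is over all chains of critical weights and all $t=t_0\le\dots\le t_q=t'$. It is $-\infty$ if no weight is critical. Let
$$
\CC(P)=\bigl\{\gamma\in C([0,1],\af):\gamma(0)=0,\ T_P(\gamma;0,t)\le0\text{ for all }t\bigr\}.
$$
A $v$-admissible $P$ is \emph{$v$-saturated} if no $v$-admissible $P'\subsetneq P$ satisfies $\CC(P)\subset\CC(P')$.
\end{dfn}

We fix the auxiliary choices once for each $P$. Proposition \ref{pro:cones} will imply that $\CC(P)$ does not depend on them. By Lemma \ref{lem:affine}, only finitely many cones occur for a given $v$.

When finite, $T_P$ is positively homogeneous, subadditive and Lipschitz as a function of $\gamma$. It is invariant under increasing changes of time, and
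$$
T_P(\gamma;t,t'')\le T_P(\gamma;t,t')+T_P(\gamma;t',t'').
$$
If $\gamma$ is piecewise linear and $t,t'$ are break points, the maximum is attained with all $t_i$ at break points. Indeed, the sum is affine in the $t_i$ that lie in one piece. Consequently $\CC(P)\subset\CC(P')$ can be tested on paths with at most $\dim V'$ linear pieces, and it is an implication between finitely many linear inequalities.

\section{Laplacians with drift}\label{sec:Laplacians}

Let $S$ act smoothly, properly and cocompactly on a connected manifold $M$ without boundary. Let $L$ be an invariant elliptic operator of second order with smooth real coefficients. Its symbol defines a complete invariant metric $\dist$, and $L=\Delta+\mathbf b+\mathbf c$ with an invariant vector field $\mathbf b$ and an invariant function $\mathbf c$. A function is \emph{harmonic} if $Lh=0$. Since $\mathbf c$ is arbitrary, eigenfunctions are included.

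The group $S$ is contractible and has no compact subgroup other than $\{e\}$. Hence there is a smooth map $s:M\to S$ with $s(gx)=gs(x)$. The manifold $B=s^{-1}(e)$ is compact, and $x=s(x)b(x)$ with $b(x)\in B$. Fix $o\in B$ and put $|g|=\dist(o,go)$. For a path $(X_t)$ in $M$, with natural filtration $(\FC_t)$, we write
$$
s_t=s(X_t),\qquad s_{t,t'}=s_t^{-1}s_{t'} .
$$
The letters $c,C$ denote positive constants whose values may change. We use three groups of standard facts; see \cite{An2}, \cite{LP} and \cite[Chapters 7, 8]{Pi}.

\smallskip
\emph{Harnack inequality.} Positive harmonic functions satisfy $|\nabla\log h|\le C$, and those with $h(o)=1$ form a compact set in $C^2_{\rm loc}$. This is uniform over the operators $L-\lambda$ with bounded $\lambda\in\R$. The \emph{$h$-process}, with law $\Prob^h_x$, has generator $\Delta+\mathbf b+2\nabla\log h$. Its drift is bounded. So it has infinite life time, and
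\begin{equation}\label{eq:tail}
\Prob^h_x\Bigl[\sup_{t\le1}\dist(x,X_t)\ge r\Bigr]\le Ce^{-r}.
\end{equation}

\emph{Martin representation.} A positive harmonic function is \emph{minimal} if it dominates no positive harmonic function other than its multiples. Let $\MC$ be the set of minimal $h$ with $h(o)=1$. Every positive harmonic $u$ equals $\int_\MC h\,\zeta(dh)$ for a unique measure $\zeta$, and $u(o)\Prob_o^u=\int\Prob^h_o\,\zeta(dh)$. For $h\in\MC$, shift invariant events are $\Prob^h_x$-trivial. There is a measurable function of the path, its \emph{Martin limit}, which equals $h$ almost surely under $\Prob^h_x$, for every $h\in\MC$.

\smallskip
\emph{Exponentials.} For $\theta\in\af^*$ there are a unique number $\Lambda(\theta)$ and a unique positive function $\varphi_\theta$ with
$$
\varphi_\theta(o)=1,\qquad\varphi_\theta(gx)=e^{\theta(g)}\varphi_\theta(x),\qquad L\varphi_\theta=\Lambda(\theta)\varphi_\theta .
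$$
This is a principal eigenvalue problem on $B$, and its solution is smooth in $\theta$. The function $\Lambda$ is proper and has positive definite Hessian. We put
$$
\Xi=\{\theta:\Lambda(\theta)=0\},\qquad v(\theta)=\nabla\Lambda(\theta)\in\af .
$$
Thus $\Xi$ is empty, a point, or the boundary of a strictly convex body. Let $\Prob^\theta_x$ be the law of the diffusion with generator $L^\theta=\Delta+\mathbf b+2\nabla\log\varphi_\theta$. Differentiation in $\theta$ shows that $A=\nabla_\theta\log\varphi_\theta:M\to\af$ satisfies
\begin{equation}\label{eq:A}
A(gx)=a(g)+A(x),\qquad L^\theta A=v(\theta).
\end{equation}
So $A(X_t)-tv(\theta)$ is a $\Prob^\theta_x$-martingale. Its bracket is the integral of a smooth function of the uniformly ergodic diffusion $b(X_t)$. It therefore satisfies the invariance principle, uniformly in the starting point, and the covariance $\operatorname{Hess}\Lambda(\theta)$ is non-degenerate.

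\begin{dfn}
Let $\theta\in\af^*$, and let $P$ be a closed connected subgroup. A \emph{$(\theta,P)$-function} is a positive harmonic function $k$ with
$$
k(px)=e^{\theta(p)-\md_P(p)}\,k(x)\quad\text{for all }p\in P,\ x\in M.
$$
\end{dfn}

\begin{thm}\label{thm:main}
\emph{(a)} If $\theta\in\Xi$ and $P$ is $v(\theta)$-admissible, there is exactly one $(\theta,P)$-function $k_{\theta,P}$ with $k_{\theta,P}(o)=1$.

\emph{(b)} The $k_{\theta,P}$-process satisfies almost surely
$$
a(s_t)/t\to v(\theta)\quad\text{and}\quad s_ty\to0\ \text{ for every }y\in S/P .
$$

\emph{(c)} The function $k_{\theta,P}$ is minimal if and only if $P$ is $v(\theta)$-saturated. The map $(\theta,P)\mapsto k_{\theta,P}$ is a bijection from the set of these saturated pairs onto $\MC$. For each $\theta\in\Xi$, the saturated subgroups form finitely many conjugacy classes.
\end{thm}

The proof is completed in \S\ref{sec:minimal}. With any $(\theta,P)$-function $k$ we associate
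$$
k(x,gP)=e^{\theta(g)-\md_P(g)}k(g^{-1}x),\qquad m_x(dy)=k(x,y)\,dy .
$$
Lemma \ref{lem:coord}(a) and the Harnack inequality give
\begin{equation}\label{eq:mx}
m_{gx}=e^{\theta(g)}g_*m_x,\qquad m_x\le e^{C\dist(x,x')}m_{x'} .
\end{equation}
The $k(\cdot,gP)$-process is the image under $g$ of the $k$-process. A shift invariant event that is almost sure for one starting point is so for all, by the maximum principle. Thus an almost sure limit statement for one $k(\cdot,y)$ carries over to all $y$. We refer to this as \emph{translation}.

\section{Brownian motion and the induced random walk}\label{sec:rw}

Fix $\theta\in\af^*$, put $v=v(\theta)$, and let $P$ be $v$-admissible. We work under $\Prob^\theta_x$, and all estimates are uniform in $x\in B$. By the strong Markov property they also apply to the increments after a stopping time. Let $\omega(n)=a(s_n)-nv$ for integer $n$, and interpolate linearly.

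\begin{lem}\label{lem:typical}
Outside an event in $\FC_n$ whose probability decays faster than every power of $n$, the following hold for all integers $0\le l<m\le n$.
\begin{itemize}
\item[(i)] $|s_{l,t}|\le\log^2n$ for $l\le t\le l+1$.
\item[(ii)] $|\omega(m)-\omega(l)|\le\sqrt{m-l}\,\log n$.
\item[(iii)] $T_P(\omega;l,m)-C\log^2n\le\log\|s_{l,m}\|\le\max\{T_P(\omega;l,m),-c(m-l)\}+C\log^2n$.
\end{itemize}
\end{lem}

\begin{proof}
Statement (i) follows from \eqref{eq:tail}, and (ii) from \eqref{eq:A} and the exponential martingale inequality.

\emph{Upper bound in} (iii). Insert \eqref{eq:diag} into each factor of $\Rs(s_{l,l+1})\cdots\Rs(s_{m-1,m})$ and expand. Terms with $\dim V$ or more factors from $\NC$ vanish, so polynomially many terms remain. By (i), each has norm at most
$$
\exp\Bigl(C\log^2n+\sum_i\beta_i(s_{t_{i-1},t_i})\Bigr)
$$
for some chain $(\beta_i)$ and integers $l=t_0\le\dots\le t_q=m$. Suppose $\beta_i(v)<0$, and let $\beta'$ be any weight or $0$. Then (ii) gives
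$$
\beta_i(s_{t_{i-1},t_i})\le-c(t_i-t_{i-1})+\beta'\bigl(\omega(t_i)-\omega(t_{i-1})\bigr)+C\log^2n .
$$
If the chain has no critical weight, take $\beta'=0$. Otherwise replace each run of non-critical weights by an adjacent critical weight $\beta'$.

\emph{Lower bound in} (iii). There are polynomially many choices of a chain $(\beta_i)$ of critical weights and integers $l=t_0<\dots<t_q=m$, so it suffices to treat one. Write $s_{l,m}=g_1u_1\cdots g_qu_q$ with $u_i=s_{t_i-1,t_i}$. Consider the multilinear map
$$
F(U_1,\dots,U_q)=\Rs(g_1)U_1\cdots\Rs(g_q)U_q\quad\text{on }\AC^q .
$$
Put $\NC^0=\AC$ and $\pi_{\beta_{q+1}}=I$. Among all choices $U_i\in\pi_{\beta_i}\NC^{k_i}\pi_{\beta_{i+1}}$ with $U_1\cdots U_q\ne0$, fix one with $\sum k_i$ maximal. By \eqref{eq:diag},
$$
\pi_{\beta_i}\Rs(g_i)U_i-e^{\beta_i(g_i)}U_i\in\pi_{\beta_i}\NC^{k_i+1}\pi_{\beta_{i+1}} .
$$
Maximality gives $\pi_{\beta_1}F(U_1,\dots,U_q)=e^{\sum\beta_i(g_i)}U_1\cdots U_q$. Hence $\|F\|\ge c\,e^{\sum\beta_i(g_i)}$.

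Now condition on all $b(X_j)$, $j\le n$, and on all unit increments except the $u_i$. Then $F$ is fixed, and the $u_i$ are independent. Their densities with respect to left Haar measure are uniformly bounded, because the transition density at time $1$ is bounded on $M\times M$ and its projection is bounded below on $B\times B$.

The entries of $f(u)=F(\Rs(u_1),\dots,\Rs(u_q))$ lie in a fixed finite-dimensional space of analytic functions on $S^q$. For such a space there are a bounded neighbourhood $U$ of the identity and $\kappa_0>0$ such that, for every member $\phi$, the set $\{u\in U:|\phi(u)|<\ep\sup_U|\phi|\}$ has measure at most $C\ep^{\kappa_0}$ \cite[Proposition 3.4]{KM}. The norms $\sup_U\|f\|$ and $\|F\|$ are equivalent. The set $\{\max|u_i|\le r\}$ is covered by $Ce^{Cr}$ left translates of $U$, and each of these translations changes the norm by a factor of at most $Ce^{Cr}$. So the conditional probability that $\max|u_i|\le r$ and $\|f(u)\|<\ep\|F\|$ is at most $Ce^{Cr}\ep^{\kappa_0}$. Take $r=\log^2n$ and $\ep=\exp(-C'\log^2n)$ with $C'$ large. Finally, by (i), $\sum\beta_i(g_i)$ differs from $\sum\beta_i(\omega(t_i)-\omega(t_{i-1}))$ by at most $C\log^2n$.
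\end{proof}

\begin{lem}\label{lem:block}
Let $\gamma\in\CC(P)$ with $T_P(\gamma;0,1)<-2$, and let $\eta>0$. There is $c>0$ such that, for all large $n$, with probability at least $c$,
$$
\sup_{t\le1}\bigl|\omega(nt)-\sqrt n\,\gamma(t)\bigr|\le\eta\sqrt n,\qquad
\|s_n\|\le e^{-2\sqrt n},\qquad|s_n0|\le e^{\eta\sqrt n}.
$$
\end{lem}

Such paths exist: take $\gamma(t)=tw$ with $\alpha_j(w)<-2$ for all $j$.

\begin{proof}
By the invariance principle, the first inequality holds with probability bounded below, even with a much smaller $\eta'$ in place of $\eta$. Lemma \ref{lem:typical}(iii) then gives the second one, as well as $\|s_m\|\le\exp(C\eta'\sqrt n+C\log^2n)$ for $m\le n$. The third follows from (i) and $|s_n0|\le\sum_{m<n}\|s_m\|\,|s_{m,m+1}0|$.
\end{proof}

\begin{lem}\label{lem:half}
Let $0\neq\beta\in\af^*$. The probability that $\beta(\omega(l))\le3n^{1/4}$ for all $l\le n$ is at most $Cn^{-1/4}$.
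\end{lem}

\begin{proof}
The martingale $\beta(A(X_t)-A(X_0)-tv)$ is a time-changed Brownian motion. Its clock at time $n$ has mean at least $2cn$ for large $n$ and variance $O(n)$. So the clock exceeds $cn$ outside probability $O(1/n)$. On the event in question together with Lemma \ref{lem:typical}(i), the martingale stays below $4n^{1/4}$ on $[0,n]$. Apply the reflection principle.
\end{proof}

\section{Rate of escape and convergence to the boundary}\label{sec:boundary}

\begin{thm}\label{thm:escape}
Let $h\in\MC$. The group $Q=\{g\in S:h(g\,\cdot)\in\R_+h\}$ is connected, and $h$ is a $(\theta,Q)$-function for a unique $\theta$. Moreover $\theta\in\Xi$, the group $Q$ is $v(\theta)$-admissible, and the $h$-process satisfies almost surely
$$
a(s_t)/t\to v(\theta)\quad\text{and}\quad s_ty\to0\ \text{ for every }y\in S/Q .
$$
\end{thm}

We call $(\theta,Q)$ the \emph{type} of $h$. We need a known distortion estimate.

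\begin{lem}\label{lem:distort}
For $X\in\nf$ we have $|\exp(tX)|=O(\sqrt t)$ as $t\to\infty$.
\end{lem}

\begin{proof}
In a nilpotent group with Lie algebra generators $X_i$, every $\exp(tX)$ is a product of boundedly many factors $\exp(t_iX_i)$ with $t_i=O(t)$. If $X$ lies in the derived algebra, one can take $t_i=O(\sqrt t)$. Both facts follow by lifting to a free nilpotent group and using its dilations.

Let $\cf$ be a Cartan subalgebra of $\sfr$. Then $\nf$ is generated by $[\cf,\cf]$ and the root spaces of the non-zero roots. The second fact gives the claim for $X\in[\cf,\cf]$. For $X$ in one of those root spaces, conjugation gives $O(\log t)$. Now apply the first fact to $N$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:escape}]
Let $P$ be the identity component of the closed group $Q$, and $Y=S/P$. The group $P$ acts on $h$ by a character. By Lemma \ref{lem:distort} and the Harnack inequality, this character is trivial on $P\cap N$. Hence $h$ is a $(\theta,P)$-function for some $\theta\in\af^*$. Let $k(x,y)$ and $m_x$ be associated with it.

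\smallskip
\emph{Step 1. Concentration.} Since $Q/P$ is discrete, there is a bounded open neighbourhood $O$ of $0$ such that the minimal functions $k(\cdot,y)$, $y\in O$, are pairwise non-proportional. Choose $y$ at random according to the normalised restriction of $m_o$ to $O$, and run the $k(\cdot,y)$-process. The resulting path is the $u$-process for $u(x)=m_x(O)$.

The conditional law of $y$ given $\FC_t$ is $m_{X_t}|_O/m_{X_t}(O)$. The Martin limit determines $y$. By martingale convergence, these laws therefore tend weakly to the point mass at $y$. For almost every $y\in O$, this holds almost surely under the $k(\cdot,y)$-process. After a translation, which also moves $O$, we may assume that $0$ is such a point.

Fix a typical path of the $h$-process. Put $\mu_t=m_{s_to}/m_{s_to}(O)$, and $g^{(t)}=s_tgs_t^{-1}$ for $g\in S$. By \eqref{eq:mx},
\begin{equation}\label{eq:mut}
\mu_t|_O\to\delta_0,\qquad g^{(t)}_*\mu_t\le Ce^{C|g|}\mu_t .
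\end{equation}

\emph{Step 2. A flow argument.} In this step $|y|$ is the Euclidean norm of the coordinates. We claim that, for every $g\in S$ and $\rho>0$,
\begin{equation}\label{eq:claim}
\mu_t\bigl\{y\in O:|g^{(t)}y|\ge\rho\bigr\}\to0 .
\end{equation}
We may assume $\{|y|\le\rho\}\subset O$. Write $g=\exp Z$ and $g_r=s_t\exp(rZ)s_t^{-1}$. By Lemma \ref{lem:coord}(b), each coordinate of $r\mapsto g_ry$ solves a monic linear differential equation with constant coefficients. It is given by the characteristic polynomial of $Z$ on $\PC$, and so \emph{does not depend on $t$ or $y$}.

Rescale an interval $J$ of length at most $1$ to $[0,1]$. The coefficients of the equation stay bounded. The solutions of supremum norm $1$ of all such equations lie in a compact subset of $C[0,1]$ that consists of non-zero analytic functions. Hence there is a function $\eta(\ep)\to0$, as $\ep\to0$, such that
\begin{equation}\label{eq:good}
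\sup_{r\in J}|g_ry|=\rho\quad\Longrightarrow\quad\bigl|\{r\in J:|g_ry|\le\ep\}\bigr|\le\eta(\ep)|J| .
\end{equation}

Let $r(y)=\inf\{r\ge0:|g_ry|\ge\rho\}$ and $E=\{y:|y|<\rho,\ r(y)\le1\}$. For $y\in E$, let $J(y)$ be the set of $r\in[r(y)-1,r(y))$ such that $|g_{r'}y|<\rho$ for all $r'\in[r,r(y))$. This is an interval of positive length that contains $0$, and \eqref{eq:good} applies to it. For $r\in J(y)$ we have $g_ry\in E$ and $J(g_ry)=J(y)-r$. Substituting $z=g_ry$ and using \eqref{eq:mut}, we get
$$
\begin{aligned}
\mu_t\bigl(E\cap\{|y|\le\ep\}\bigr)
&=\int_{-1}^1\!\int_E\frac{\mathbf 1[r\in J(y),\,|y|\le\ep]}{|J(y)|}\,\mu_t(dy)\,dr\\
&\le C\int_{-1}^1\!\int_E\frac{\mathbf 1[-r\in J(z),\,|g_{-r}z|\le\ep]}{|J(z)|}\,\mu_t(dz)\,dr
\le C\eta(\ep).
\end{aligned}
$$
Since $\mu_t(O\cap\{|y|>\ep\})\to0$ for each $\ep$, this proves \eqref{eq:claim}.

\smallskip
\emph{Step 3. Contraction.} For any finitely many $g_i\in S$, \eqref{eq:mut} and \eqref{eq:claim} provide points $y(t)\to0$ with $g_i^{(t)}y(t)\to0$ for all $i$. Take $g_j=\exp Z_j$. Then Lemma \ref{lem:coord}(a) gives
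\begin{equation}\label{eq:minus}
\alpha_j(s_t)\to-\infty\quad\text{for all }j .
\end{equation}
So $P$ is contractive. In particular $PN=S$, and $\theta$ is unique.

Embed $Y$ into $V$. Choose finitely many $g_i$ whose affine hull, in the space of affine maps of $V$, contains all of $S$. Some $p\in P$ satisfies $p^nz\to0$ for all $z\in V$. Since the hull is closed, it contains the constant map $z\mapsto g0=\lim gp^nz$ for each $g\in S$. Thus $g0=\sum c_ig_iz$ for all $z$, with $\sum c_i=1$. Taking $z=s_t^{-1}y(t)$, we obtain
$$
s_tg0=\sum_ic_i\,g_i^{(t)}y(t)\to0 .
$$
If $g\in Q$, then $(gX_t)$ is again an $h$-process. So $gs_t0\to0$ as well, which forces $g0=0$. Hence $Q=P$.

\smallskip
\emph{Step 4. Velocity.} For $g\in S$ and $x\in M$, \eqref{eq:mx} and \eqref{eq:claim} give
$$
u(s_tgx)=e^{\theta(g)}m_{s_tx}\bigl\{y:g^{(t)}y\in O\bigr\}\ge e^{\theta(g)}\bigl(1-o(1)\bigr)u(s_tx).
$$
Every limit point $\varphi$ of $u(s_t\,\cdot)/u(s_to)$ is positive harmonic and satisfies $\varphi(gx)\ge e^{\theta(g)}\varphi(x)$ for all $g$ and $x$. Using $g^{-1}$, we get equality. Therefore $\Lambda(\theta)=0$ and $\varphi=\varphi_\theta$, and $|\nabla\log(u/\varphi_\theta)|(X_t)\to0$.

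The same reasoning applies to almost every point of $O$ in place of $0$, hence to almost every path of the $u$-process. That process has generator $L^\theta+2\nabla\log(u/\varphi_\theta)$. By \eqref{eq:A}, $A(X_t)-tv(\theta)$ is the sum of a martingale with bracket $O(t)$ and a term $o(t)$. So $a(s_t)/t\to v(\theta)$ almost surely. By translation this holds for the $h$-process, and \eqref{eq:minus} gives $\alpha_j(v(\theta))\le0$.
\end{proof}

\section{Stationary Radon measures}\label{sec:Radon}

Fix $\theta\in\Xi$, put $v=v(\theta)$, and let $P$ be $v$-admissible, with $Y\subset V$. We write $\Prob$ and $\Ex$ for probability and expectation under $\Prob_o^\theta$.

A \emph{stationary family} consists of non-zero Radon measures $\nu_x$ on $Y$ such that $\nu_{gx}=g_*\nu_x$ and $x\mapsto\varphi_\theta(x)\nu_x(E)$ is harmonic for every bounded Borel set $E$. A $(\theta,P)$-function gives such a family by $\nu_x=m_x/\varphi_\theta(x)$.

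Every stationary family arises in this way. Indeed, the Harnack inequality gives $\nu_x\le e^{C\dist(x,x')}\nu_{x'}$. So convolution with a smooth approximate identity of $S$ changes $\nu_x$ by a factor that tends uniformly to $1$. Hence $\nu_x$ has a continuous positive density. Its value at $0$, multiplied by $\varphi_\theta(x)$, is a limit of positive harmonic functions, and it is a $(\theta,P)$-function $k$.

On pairs (path, $y$) we define the $\sigma$-finite measure
$$
\Ws=\int_Y\Prob_o^{k(\cdot,y)}\otimes\delta_y\;\nu_o(dy).
$$
If $\sigma$ is a bounded stopping time and $F\ge0$ depends on $y$ and on the path up to time $\sigma$, then
\begin{equation}\label{eq:W}
\int F\,d\Ws=\Ex\int_YF(\cdot,y)\,\nu_{X_\sigma}(dy).
\end{equation}
Put $K_r=\{y\in Y:|y|\le e^r\}$ and $\Phi(r)=\nu_o(K_r)$. Since $B$ is compact,
\begin{equation}\label{eq:compare}
c\,\nu_o\bigl(s(x)^{-1}E\bigr)\le\nu_x(E)\le C\,\nu_o\bigl(s(x)^{-1}E\bigr).
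\end{equation}

\begin{lem}\label{lem:doubling}
There is $\kappa>0$ with the following properties.

\emph{(a)} $\Phi(\ell r)\le C\ell^\kappa\Phi(r)$ for $\ell,r\ge1$.

\emph{(b)} $\Ws[E,\,y\in K]\le C_K\,n^\kappa\,\Prob[E]^{1/2}$ for bounded $K\subset Y$ and $E\in\FC_n$.

In particular, $\Ws$-almost everywhere, the estimates of Lemma \ref{lem:typical}, for any given $v$-admissible subgroup, hold for all large $n$, and $a(s_t)/t\to v$.
\end{lem}

\begin{proof}
Let $r$ be large and $n=\lceil r^2\rceil$. By Lemma \ref{lem:block} with $\eta=1/2$, we have $s_nK_{2r}\subset K_r$ with probability at least $c$. Hence $\Phi(r)=\Ex\,\nu_{X_n}(K_r)\ge c\,\Phi(2r)$, which gives (a). By (a) and \eqref{eq:compare}, $\nu_x(K)\le C_K(1+\dist(o,x))^\kappa$. Now (b) follows from \eqref{eq:W}, \eqref{eq:tail} and the Cauchy--Schwarz inequality. The last assertion follows by the Borel--Cantelli lemma.
\end{proof}

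Call the family \emph{contracting} if, $\Ws$-almost everywhere, $s_nz\to y$ for all $z\in Y$. This then holds for all $z\in V$, so that $\|s_n\|\to0$. \emph{For the rest of this section all families are contracting.} Put
$$
\tau=\min\{n\in\mathbb N:\|s_n\|>R\text{ or }|s_n0|>R\},\qquad\pp(n)=\Prob[\tau>n],
$$
and $K=\{y\in Y:|y|\le R+2\}$. Here $R>1$ is any number so large that $\Ws[\tau=\infty]>0$. On $[\tau=\infty]$ we have $y\in K$, so Lemma \ref{lem:doubling}(b) gives $\pp(n)\ge cn^{-2\kappa}$.

Fix $\kappa'>2\kappa$. We call $n$ a \emph{record} if
$$
\pp(m)\le(n/m)^{\kappa'}\pp(n)\quad\text{for }1\le m\le n .
$$
Since $n^{\kappa'}\pp(n)$ is unbounded, there are infinitely many records. They depend on the family only through the choice of $R$ and $\kappa'$.

\begin{lem}\label{lem:size}
Almost everywhere on $[\tau=\infty]$ with respect to $\Ws$, for all large $n$,
$$
\log\bigl(1+|s_n^{-1}y|\bigr)\le C\bigl(|\omega(n)|+\log^2n\bigr),
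$$
where $C$ is deterministic.
\end{lem}

\begin{proof}
Suppose that (i) and (ii) of Lemma \ref{lem:typical} hold from $n_0\ge2$ onwards. Fix $m$, and put $z_n=s_{n,m}0$ for $n_0\le n\le m$. In a triangular basis,
$$
(gz)^j=e^{\beta_j(g)}z^j+\sum_{i<j}\Rs(g)_{ji}z^i+(g0)^j .
$$
We prove the bound for $z_n^j$ by induction on $j$, uniformly in $m$. Letting $m\to\infty$ then gives the lemma.

If $\beta_j$ is critical, we use $s_nz_n=s_m0$ and $\tau=\infty$. They give
$$
|z_n^j|\le Ce^{-\beta_j(\omega(n))}\Bigl(1+\sum_{i<j}|z_n^i|\Bigr).
$$
If $\beta_j(v)<0$, we iterate $z_l=s_{l,l+1}z_{l+1}$ up to $z_m=0$. By (i) and the induction hypothesis,
$$
|z^j_n|\le\sum_{l\ge n}\exp\bigl(\beta_j(s_{n,l})+C|\omega(l+1)|+C\log^2l\bigr).
$$
By (ii), $|\omega(l)-\omega(n)|\le\ep(l-n)+\ep^{-1}\log^2l$ for every $\ep>0$. So the sum is at most
$$
e^{C|\omega(n)|}\sum_{l\ge n}e^{-c(l-n)+C\log^2l}\le e^{C|\omega(n)|+C'\log^2n}.\qedhere
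$$
\end{proof}

Let $\sigma(n,r)$ be the first integer $j\ge n/2$ with $j<\tau$ and $\|s_j\|\le e^{-r}$, or $\infty$ if there is none. If $\sigma=\sigma(n,r)$ is finite, then $s_\sigma$ maps $\{z\in Y:|z|\le e^r+1\}$ into $K$. Therefore
\begin{equation}\label{eq:deep}
\nu_{X_\sigma}(K)\ge c\,\Phi(r).
\end{equation}

\begin{lem}\label{lem:survive}
\emph{(a)} $\pp(n)\,\Phi(\sqrt n/\log n)\le C$ for all large $n$.

\emph{(b)} There are $\eta\in(0,1)$ and $C_0$, depending on the family only through $R$ and $\kappa'$, such that for all large records $n$, with $\sigma=\sigma(n,\eta\sqrt n)$,
$$
\Prob\bigl[\sigma\le n,\ |\omega(\sigma)|\le C_0\sqrt n\,\bigr]\ge\pp(n)/2 .
$$

\emph{(c)} $\pp(n)\,\Phi(\sqrt n)\ge c$ for all large records $n$.
\end{lem}

\begin{proof}
Let $r$ be large, and cut $[\lceil n/2\rceil,n]$ into blocks of length $\lceil r^2\rceil$. By Lemma \ref{lem:block}, the increment over each block has norm at most $e^{-2r}$ with conditional probability at least $c$. If this happens and $\tau>n$, then $\|s_j\|\le Re^{-2r}\le e^{-r}$ at the end of that block. Hence
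\begin{equation}\label{eq:sep}
\Prob[\tau>n,\ \sigma(n,r)>n]\le C\,\pp(\lceil n/2\rceil)\,e^{-cn/r^2}.
\end{equation}

(a) For $r=\sqrt n/\log n$ and large $n$, the right hand side is at most $\pp(n)/2$, since $\pp(n)\ge cn^{-2\kappa}$. By \eqref{eq:W} at time $\sigma(n,r)\wedge n$ and \eqref{eq:deep}, we get $\nu_o(K)\ge c\,\Phi(r)\pp(n)$.

(b) Let $n$ be a record, $q>2\kappa'$ and $q\ge 1$, and $n_i=\lfloor2^{-i}n\rfloor$. Then $\pp(n_{i+1})\le C2^{i\kappa'}\pp(n)$. Given $\FC_{n_{i+1}}$, the oscillation of $\omega$ on $[n_{i+1},n_i]$ has $L^q$-norm at most $C\sqrt{n_i}$. By Minkowski's inequality,
\begin{equation}\label{eq:moment}
\Ex\Bigl[\max_{j\le n}|\omega(j)|^q;\,\tau>n\Bigr]^{1/q}
\le C\sum_i\sqrt{n_i}\;\pp(n_{i+1})^{1/q}\le C\sqrt n\;\pp(n)^{1/q}.
\end{equation}
So $\Prob[\tau>n,\ \max_{j\le n}|\omega(j)|>C_0\sqrt n]\le\pp(n)/4$ if $C_0$ is large. For $r=\eta\sqrt n$ with small $\eta$, the right hand side of \eqref{eq:sep} is also at most $\pp(n)/4$.

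(c) By Lemma \ref{lem:size}, the event that $\tau>n$ and $s_n^{-1}y\in K_{C(|\omega(n)|+\sqrt n)}$ has $\Ws$-measure at least $c$ for all large $n$. By \eqref{eq:W}, \eqref{eq:compare} and Lemma \ref{lem:doubling}(a), its measure is at most
$$
C\,\Phi(\sqrt n)\;\Ex\bigl[(1+|\omega(n)|/\sqrt n)^\kappa;\,\tau>n\bigr].
$$
At records, \eqref{eq:moment} bounds this by $C\,\Phi(\sqrt n)\pp(n)$.
\end{proof}

The next proposition is the source of uniqueness.

\begin{pro}\label{pro:overlap}
Let $\nu$ and $\nu'$ be contracting stationary families on $Y$. Then the path marginals of $\Ws$ and $\Ws'$ are not mutually singular.
\end{pro}

\begin{proof}
Choose $R$ and $\kappa'$ that serve for both families. Restricted to $[y\in K]$, the two path marginals are finite measures, with densities $\nu_{X_m}(K)$ and $\nu'_{X_m}(K)$ on $\FC_m$ with respect to $\Prob$. Let $f(x)=\min\{\nu_x(K),\nu'_x(K)\}$. If the measures were singular, $\Ex f(X_m)$ would tend to $0$.

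But $f(X_m)$ is a supermartingale. For large records $n$, with $\sigma$ as in Lemma \ref{lem:survive}(b), inequality \eqref{eq:deep} gives
$$
\Ex f(X_{\lceil n/2\rceil})\ge\Ex[f(X_\sigma);\,\sigma\le n]
\ge c\,\pp(n)\min\{\Phi(\eta\sqrt n),\Phi'(\eta\sqrt n)\}.
$$
By Lemmas \ref{lem:doubling}(a) and \ref{lem:survive}(c), the right hand side is bounded away from $0$.
\end{proof}

We now decide on which other homogeneous spaces the same paths converge.

\begin{pro}\label{pro:cones}
Let $\nu$ be a contracting stationary family on $S/P$. Let $P'$ be $v$-admissible, with $Y'=S/P'$ and associated norm $\|\cdot\|'$.

\emph{(a)} If $\CC(P)\subset\CC(P')$, then $\Ws$-almost everywhere there is $y'\in Y'$ with $s_tz\to y'$ for all $z\in Y'$.

\emph{(b)} Otherwise $\|s_n\|'$ is unbounded on a set of positive $\Ws$-measure.
\end{pro}

\begin{proof}
Fix $w\in\af$ on which all weights of $P$ are negative.

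(a) It suffices to prove, almost everywhere,
\begin{equation}\label{eq:goal}
T_{P'}(\omega;0,n)\le-cn^{1/4}\quad\text{for all large }n .
\end{equation}
Indeed, Lemma \ref{lem:typical}, transferred by Lemma \ref{lem:doubling}, then shows that $\|s_n\|'$ and $\sup_{n\le t\le n+1}|s_tz-s_nz|$ are $O(\exp(-cn^{1/4}))$. If $P$ has no critical weight, then $\CC(P')$ contains all paths. So $P'$ has none either, and \eqref{eq:goal} is trivial. Assume now that $P$ has a critical weight.

We first prove \eqref{eq:goal} for $P$ itself. Let $E_n$ be the event that
$$
\tau>n,\qquad s_{3n}^{-1}y\in K_{\sqrt n\log^2n},\qquad T_P(\omega;0,l)\le n^{1/4}\text{ for all integers }l\le3n,
$$
and that $T_P(\omega;0,j)\ge-2n^{1/4}$ for some integer $j\in[n,2n]$. Almost everywhere on $[\tau=\infty]$, the three displayed conditions hold for large $n$, by Lemmas \ref{lem:size} and \ref{lem:typical}.

Let $j$ be the first integer as above, and $\beta$ the last weight of a maximising chain at time $j$. Extending the last interval gives
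$$
T_P(\omega;0,l)\ge T_P(\omega;0,j)+\beta\bigl(\omega(l)-\omega(j)\bigr)\quad\text{for }l\ge j .
$$
So on $E_n$ we have $\beta(\omega(l)-\omega(j))\le3n^{1/4}$ for $j\le l\le j+n$. By \eqref{eq:W} at time $3n$ and Lemmas \ref{lem:half}, \ref{lem:doubling}(a) and \ref{lem:survive}(a),
$$
\Ws[E_n]\le C\,\Phi(\sqrt n\log^2n)\,\pp(n)\,n^{-1/4}\le C(\log n)^{3\kappa}n^{-1/4}.
$$
This is summable over the powers of $2$, and $R$ can be taken arbitrarily large. Hence almost every path has a constant $C_1$ with
$$
T_P(\omega;0,t)\le C_1-t^{1/4}/2\quad\text{for all }t\ge0 .
$$

The paths $t\mapsto tw'$, with $w'$ near $w$, lie in $\CC(P)\subset\CC(P')$. So the critical weights of $P'$ are also negative on $w$. For a small fixed $\ep>0$, the path $\gamma(t)=\omega(t)-\ep t^{1/4}w$ satisfies $T_P(\gamma;0,t)\le C_1$ for all $t$. Precede $\gamma$ by a sufficiently long segment in direction $w$. By subadditivity in time, every initial piece of the concatenation lies, after reparametrisation, in $\CC(P)$, hence in $\CC(P')$. Therefore $T_{P'}(\gamma;0,t)$ is bounded above. Adding $\ep t^{1/4}w$ again gives \eqref{eq:goal}.

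(b) After restriction and reparametrisation, there is $\gamma_0\in\CC(P)$ with $T_{P'}(\gamma_0;0,1)>0$. Put $\gamma(t)=\ell(\gamma_0(t)+\ep tw)$, with $\ep$ small and fixed and $\ell$ large. Then $\gamma$ satisfies the hypothesis of Lemma \ref{lem:block}, and $T_{P'}(\gamma;0,1)\ge c\ell$.

Let $n$ be a large record. Let $G_n$ be the event of Lemma \ref{lem:survive}(b), intersected with the event of Lemma \ref{lem:block}, for $\gamma$ and the same $\eta$, for the increments during $[\sigma,\sigma+n]$. Extending the first interval of a chain back to time $0$, we get on $G_n$
$$
T_{P'}(\omega;0,\sigma+n)\ge T_{P'}(\omega;\sigma,\sigma+n)-C|\omega(\sigma)|\ge(c\ell-C-CC_0)\sqrt n\ge\sqrt n,
$$
once $\ell$ is fixed large enough.

We have $\Prob[G_n]\ge c\,\pp(n)$. On $G_n$, the element $s_{\sigma,\sigma+n}$ maps $K_{\sqrt n}$ into $\{|z|\le e^{\eta\sqrt n}+1\}$, so that $s_{\sigma+n}K_{\sqrt n}\subset K$. By \eqref{eq:W} and Lemma \ref{lem:survive}(c),
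$$
\Ws[G_n,\,y\in K]\ge c\,\pp(n)\,\Phi(\sqrt n)\ge c'>0 .
$$
Since $\Ws[y\in K]<\infty$, infinitely many $G_n$ occur on a set of positive measure. The lower bound in Lemma \ref{lem:typical}(iii), for $P'$, finishes the proof.
\end{proof}

\section{The minimal harmonic functions}\label{sec:minimal}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Fix $\theta\in\Xi$ and $v=v(\theta)$.

\smallskip
\emph{Step 1. A minimal function is determined by its type.} Let $h,h'\in\MC$ both have type $(\theta,P)$. Their families are contracting, by Theorem \ref{thm:escape} and translation. Under $\Ws$ we have $y=\lim s_n0$, and the Martin limit is proportional to $k(\cdot,y)$. Under $\Ws'$ it is proportional to $k'(\cdot,y)$. If $h\ne h'$, these functions are non-proportional for every $y$, so the path marginals are singular. This contradicts Proposition \ref{pro:overlap}.

Next, let $h$ have type $(\theta,P)$, and let $P'$ be any $v$-admissible subgroup. Then
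\begin{equation}\label{eq:conj}
\CC(P)\subset\CC(P')\quad\Longrightarrow\quad P\text{ is contained in a conjugate of }P'.
\end{equation}
Indeed, by Proposition \ref{pro:cones}(a) and translation, the $h$-process has a limit $y'\in S/P'$. By minimality, $y'$ is almost surely constant and independent of the starting point. Since $P$ preserves the $h$-process, it fixes $y'$.

By \eqref{eq:conj}, two types $(\theta,P)$ and $(\theta,P')$ with the same cone have conjugate subgroups. There are finitely many cones. So the minimal functions with exponent $\theta$ form finitely many $S$-orbits.

\smallskip
\emph{Step 2. Existence.} From now on $P$ is any $v$-admissible subgroup. Choose $w$ with $\alpha_j(w)<0$ for all $j$. As $\nabla\Lambda$ is a local diffeomorphism, there are $\theta_\ep\to\theta$ with $v(\theta_\ep)=v+\ep w$. For this drift, $P$ is admissible and has no critical weight. By Lemma \ref{lem:typical}, $s_t0$ converges in $Y$ almost surely under $\Prob_x^{\theta_\ep}$. The laws of the limit form a stationary family for the operator $L-\Lambda(\theta_\ep)$. This gives a $(\theta_\ep,P)$-function for that operator. Normalise it at $o$. By Harnack compactness, a subsequence converges to a $(\theta,P)$-function for $L$.

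\smallskip
\emph{Step 3. Uniqueness.} Let $k=\int_\MC h\,\zeta(dh)$ be any $(\theta,P)$-function. By Lemma \ref{lem:doubling} and translation, the $k$-process has velocity $v$. Since $\nabla\Lambda$ is injective, Theorem \ref{thm:escape} shows that $\zeta$ is carried by the finitely many orbits of Step 1.

Take an orbit of positive mass, with a representative $k'$ of type $(\theta,P')$, and identify it with $Y'=S/P'$. The corresponding part of $k$ is
$$
k_1=\int_{Y'}k'(\cdot,y')\,\zeta'(dy'),
$$
where $\zeta'$ is a Radon measure. By uniqueness of the Martin representation, $k_1$ is again a $(\theta,P)$-function, and $\zeta'(pE)=e^{\md_{P'}(p)-\md_P(p)}\zeta'(E)$ for $p\in P$. We may therefore define
$$
\zeta'_{gP}=e^{\md_{P'}(g)-\md_P(g)}g_*\zeta',\qquad\Pi=\int_Y\delta_y\otimes\zeta'_y\;dy .
$$
Then $k_1(\cdot,y)=\int k'(\cdot,y')\,\zeta'_y(dy')$. The Radon measure $\Pi$ on $Y\times Y'$ satisfies $\Pi(gE)=e^{\md_{P'}(g)}\Pi(E)$, which is the transformation rule of Lebesgue measure $dy'$.

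Disintegrate $\Pi$ with respect to $dy'$. The conditional measures on $Y$ are Radon and almost everywhere equivariant. As $Y'$ is homogeneous, they can be chosen equivariant everywhere. The one over the base point is a non-zero $P'$-invariant Radon measure $\zeta''$ on $Y$.

Since $P'N=S$, there is $p'\in P'$ with $a(p')=w$. Its iterates contract every compact subset of $Y$ to a single point $y_0$. So $\zeta''$ is a point mass at $y_0$, and $y_0$ is the unique fixed point of $P'$ in $Y$. Thus there is exactly one equivariant map $\mathrm{pr}:Y'\to Y$, and $\Pi$ is a multiple of the image of $dy'$ on its graph. Changing the representative $k'$, we may assume $y_0=0$, that is, $P'\subset P$.

It follows that the stationary family of $k_1$ is a multiple of $\mathrm{pr}_*\nu'_x$, and that its measure $\Ws$ is the same multiple of the image of $\Ws'$ under $y'\mapsto\mathrm{pr}(y')$. In particular the family is contracting, and its Martin limits lie in the chosen orbit. By Proposition \ref{pro:overlap}, no second orbit can occur, either for $k$ or for any other $(\theta,P)$-function. So $k=k_1$, and $k$ is unique up to a factor. This proves (a). Statement (b) follows from Theorem \ref{thm:escape} for $k'$, by applying $\mathrm{pr}$ and translation.

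\smallskip
\emph{Step 4. Minimality.} The measure $\zeta'$ is $P$-quasi-invariant and carried by the fibre $P/P'$. Hence $k$ is minimal if and only if $P'=P$, and then $(\theta,P)$ is its type. In that case \eqref{eq:conj} shows, by dimension, that $P$ is saturated. If $P'\ne P$, then $\|s_n\|'\to0$ holds $\Ws$-almost everywhere. Proposition \ref{pro:cones}(b) gives $\CC(P)\subset\CC(P')$, so $P$ is not saturated.

By Theorem \ref{thm:escape} and (a), each $h\in\MC$ equals $k_{\theta,P}$ for its type $(\theta,P)$. So the saturated pairs are exactly the types, and Step 1 completes the proof of (c).
\end{proof}

\begin{cor}\label{cor:alg}
Let $G$ have finite index in the group of real points of a linear algebraic group. Suppose that $G$ acts smoothly, properly and cocompactly on $M$ and preserves $L$. Then Theorem \ref{thm:main} describes all minimal positive solutions of $Lh=0$.
\end{cor}

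\begin{proof}
Take for $S$ the product of the unipotent radical with the solvable factor of an Iwasawa decomposition of a reductive Levi subgroup. It is closed, cocompact, simply connected and triangular.
\end{proof}

\begin{cor}\label{cor:Radon}
Let $(\mu_t)$ be the convolution semigroup of a left invariant elliptic operator $L$ on $S$ with $L1=0$, and let $P$ be $v(0)$-admissible. Up to a factor, $S/P$ carries exactly one non-zero Radon measure $\nu$ with $\mu_t*\nu=\nu$ for all $t$.
\end{cor}

\begin{proof}
These measures correspond to the stationary families $\nu_g=g_*\nu$ for $M=S$ and $\theta=0$. Apply Theorem \ref{thm:main}(a).
\end{proof}

For instance, take three independent copies of the diffusion generated by $\partial_z^2+e^{2z}\partial_x^2$ on the affine group of the line. The induced process on $\R^3$ is the image of a three-dimensional Brownian motion under coordinatewise $\sinh$. It is transient, and Corollary \ref{cor:Radon} still applies.

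\begin{exa}
A contractive $P$ contains a regular element of $\sfr$ in its Lie algebra, and $\sfr/\pf$ has no zero weight. So $\pf$ contains a Cartan subalgebra $\cf$. These are all conjugate, so we fix $\cf$ and write $\sfr^\lambda$ for its root spaces, with $\sfr^0=\cf$.

\smallskip
(a) \emph{Regular drift.} Suppose that no non-zero root vanishes at $v$. Then no weight is critical, and the saturated subgroups are the conjugates of $\exp\bigoplus_{\lambda(v)\ge0}\sfr^\lambda$. Here $k_{\theta,P}/\varphi_\theta$ is the usual Poisson kernel of $L^\theta$.

\smallskip
(b) \emph{Diagonal actions.} Let $S=\R^m\rtimes\af$, where $\af$ acts diagonally with non-zero roots $\lambda_1,\dots,\lambda_m$. Then $V=Y$, and all chains are constant. So $\CC(P)$ records exactly the convex cone spanned by the critical weights. Up to conjugacy, the saturated subgroups are
$$
P_I=\{x\in\R^m:x_i=0\text{ for }i\in I\}\rtimes\af,\qquad
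I=\{i:\lambda_i(v)<0\text{ or }\lambda_i\in\Gamma\},
$$
where $\Gamma$ is $\{0\}$ or a pointed convex cone spanned by roots that vanish at $v$.

For the horocyclic product of $m$ hyperbolic planes, the roots satisfy a single relation, which has positive coefficients. Then $I$ ranges over the proper subsets of $\{1,\dots,m\}$ with
$$
\{i:\lambda_i(v)<0\}\subset I\subset\{i:\lambda_i(v)\le0\}.
$$
When $\Xi$ is a point, this gives $2^m-1$ orbits. For $m=2$, the minimal boundary consists of two lines, and of one further point when $\Xi$ is a point. This recovers the result of \cite{BSW}, now for every left invariant elliptic operator on $\Sol$.

\smallskip
(c) \emph{Roots alone do not suffice.} Let $\nf$ have a basis $X_1,\dots,X_4$ whose only non-zero bracket is $[X_1,X_2]=X_3$. Let $\af=\R^2$ act diagonally with roots $\lambda,\lambda',\lambda+\lambda',\lambda+\lambda'$, where $\lambda,\lambda'$ are independent, and let $v=0$. For $\pf=\af+\R X_2+\R X_3$, the cone $\CC(P)$ is given by
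$$
\lambda(\gamma(t))\le0,\qquad(\lambda+\lambda')(\gamma(t))\le0 .
$$
For $\pf'=\af+\R X_2$ the same weights occur. But $(\lambda+\lambda',\lambda)$ is now a chain, and it adds the condition
$$
\lambda'(\gamma(t_1))+\lambda(\gamma(t))\le0\quad\text{for }t_1\le t .
$$
Both subgroups are saturated. They give different orbits of minimal functions, which are distinguished by the order in which the path visits the directions of $\af$.
\end{exa}

\begin{rmk}
Theorem \ref{thm:main} does not extend to all solvable groups. The universal cover of the motion group of the plane acts simply transitively on Euclidean $\R^3$. The function $e^{x_1}$ is minimal for $\Delta-1$, and its stabiliser $\R^2\times\mathbb Z$ is not connected.
\end{rmk}

\end{document}
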